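\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{defi}[prop]{Definition}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\TY}{{\rm TY}}
\newcommand{\Cal}{{\rm Cal}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title[Ancient flows with unbounded scalar curvature]{A note on ancient K\"ahler-Ricci flows with unbounded scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the scalar curvature of an ancient Ricci flow on a closed manifold can be unbounded as $t\to-\infty$. Every Fano manifold of dimension $n\ge2$ with a smooth anticanonical divisor carries an ancient K\"ahler-Ricci flow which emerges from the Tian-Yau metric, and whose maximal scalar curvature is asymptotic to $n|t|^{n-1}$. We also show that the growth is at most of order $|t|^{2n-2}$ for every ancient flow in a multiple of the first Chern class of a Fano manifold.
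\end{abstract}

\maketitle

\section{Introduction}

A curvature bound as $t\to-\infty$ is usually the first step in the study of an ancient Ricci flow. When a Harnack inequality is available \cite{Ha,Ca}, the scalar curvature $R$ is nondecreasing in time, and so it is bounded near $t=-\infty$. This is used in the classification of compact ancient solutions on surfaces by Daskalopoulos-Hamilton-Sesum \cite{DHS}. For compact $\kappa$-noncollapsed ancient K\"ahler-Ricci flows with nonnegative bisectional curvature, Deng-Zhu \cite{DZ} proved the stronger bound $R\le C/|t|$ and deduced a classification, which Li \cite{Li} extended to the noncompact case.

Much less is known without a sign condition on the curvature. Brendle-Kapouleas \cite{BK} constructed a compact ancient solution whose curvature tensor grows like $|t|^{1/2}$, but its Ricci curvature tends to zero. The collapsed examples in \cite{BKN,BBLL} have bounded curvature near $t=-\infty$. In the K\"ahler case, Jian-Song \cite{JS} recently proved a Type I bound for $R$ at every finite time singularity of a compact flow, and Li-Zhang \cite{LZ} proved that every shrinking soliton has bounded scalar curvature. These results leave the following question: \emph{must the scalar curvature of an ancient Ricci flow on a closed manifold stay bounded as $t\to-\infty$?} As far as we know, it has been open even for K\"ahler metrics.

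We show that the answer is no, already on $\mathbb{CP}^2$. We write the K\"ahler-Ricci flow as
\begin{align}\label{krf}
\partial_t\omega=-\Ric(\omega),\qquad R=\tr_\omega\Ric(\omega).
\end{align}
Then $2\omega(\cdot,J\cdot)$ solves Hamilton's Ricci flow and has scalar curvature $R$.

\begin{theo}\label{main}
Let $X$ be a Fano manifold of dimension $n\ge2$ and let $D\in|-K_X|$ be a smooth divisor. Then there is a solution $\omega(t)\in2\pi|t|c_1(X)$ of \eqref{krf} on $X\times(-\infty,0)$ with the following properties as $t\to-\infty$.
\begin{enumerate}
\item $\max_XR(\cdot,t)=(n+o(1))|t|^{n-1}$.
\item $C^{-1}|t|^{\frac{n+1}2}\le\diam(X,\omega(t))\le C|t|^{\frac{n+1}2}$ for some constant $C$.
\item $\omega(t)$ converges in $C^\infty_{\rm loc}(X\setminus D)$ to the complete Ricci-flat metric of Tian-Yau.
\item For $x\in D$, the pointed manifolds $(X,n|t|^{n-1}\omega(t),x)$ converge in the Cheeger-Gromov sense to the product of $\mathbb C^{n-1}$ and the cigar soliton.
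\end{enumerate}
\end{theo}

The theorem applies to $\mathbb{CP}^n$ and to every del Pezzo surface. No symmetry is involved; on a cubic surface, for example, a K\"ahler metric has no nonzero Killing field. In the opposite direction, the growth is always polynomial, with no assumption on curvature or collapsing.

\begin{theo}\label{upper}
Let $X$ be a Fano manifold of dimension $n\ge1$ and let $\omega(t)\in2\pi|t|c_1(X)$ solve \eqref{krf} on $X\times(-\infty,0)$. Then there is a constant $C$ such that, for all $t\le-1$,
\begin{align*}
0\le R\le C|t|^{2n-2}\qquad\text{and}\qquad R\le\frac{C}{t^2}\big(|t|+\diam(X,\omega(t))^2\big).
\end{align*}
\end{theo}

Up to a translation in time, this covers every ancient K\"ahler-Ricci flow on $\mathbb{CP}^n$. The second bound is attained, up to a constant, by the flows of Theorem \ref{main}. The best exponent in the first bound lies between $n-1$ and $2n-2$, and we do not determine it when $n\ge2$.

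The metric in Theorem \ref{main} (3) was constructed in \cite{TY}, and its decay estimate is due to Hein \cite{He}. We use the following statement (cf. \cite[Section 3]{HSVZ}).

\begin{theo}\label{TY}
Let $X$ and $D=\{S=0\}$ be as in Theorem \ref{main}. There are a Hermitian metric on $-K_X$, whose curvature form $\theta$ is K\"ahler on $X$ and Ricci-flat on $D$, and a smooth function $\phi_\TY$ on $X\setminus D$, with the following properties. Put $y=-\log|S|^2$ and, where $y>0$,
\begin{align*}
F=\tfrac n{n+1}\,y^{\frac{n+1}n},\qquad\omega_\Cal=\ddb F.
\end{align*}
Then $\omega_\TY=\ddb\phi_\TY$ is a complete K\"ahler metric, and $\mu=\omega_\TY^n$ is a constant multiple of $S^{-1}\wedge\overline{S^{-1}}$. Moreover, there is $\delta>0$ such that, with respect to $\omega_\Cal$ and for large $y$,
\begin{align}\label{decay}
|\nabla^k(\phi_\TY-F)|\le C_ke^{-\delta\sqrt y},\qquad k\ge0.
\end{align}
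\end{theo}

In the main step of \cite{DZ}, a differential inequality for $1/\max R$, taken from Brendle \cite{Br}, shows that a solution which is not of Type I is almost stationary near a sequence of curvature maxima. It is therefore modelled on a steady soliton, and this is excluded by noncollapsing. Our solutions are also modelled on a steady soliton near their curvature maxima. The end of $\omega_\TY$ is a circle bundle whose circles shrink at infinity, and we close it with a family of cigars. As $t\to-\infty$, the cigars move outwards. They are almost stationary on their own time scale, but they become thinner and thinner. Changing their profile gives barriers (cf. Lemma \ref{lem-barrier}), and these trap an ancient solution with an error below the scale of the cigars (cf. Proposition \ref{prop-exist}). Theorem \ref{upper} is proved by applying the same kind of differential inequality to the Ricci potential (cf. Lemma \ref{lem-grad}).

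The closest earlier construction we know is elliptic. Confirming a conjecture of Donaldson, Biquard-Guenancia \cite{BG} obtained $\omega_\TY$ as a rescaled limit of K\"ahler-Einstein metrics with small cone angles along $D$. For $n=1$, the counterpart of our flow is the King-Rosenau solution (cf. \cite{DHS}). Obtaining an ancient solution as a limit of flows starting at very negative times is a standard method, used for instance in \cite{BBLL}.

\section{Proof of Theorem \ref{main}}

Throughout the paper $\tau=-t$, $\Delta=\tr_\omega\ddb$ and $\Box=\partial_t-\Delta$. In this section
\begin{align*}
\lambda=n\tau^{n-1},\qquad\eta=y-\tau^n,
\end{align*}
and the estimates are for $\tau\ge\tau_0$, where $\tau_0$ is large. Constants depend only on the data of Theorem \ref{TY}; in particular, they do not depend on the parameters $\kappa$ and $T$ below. We write $O(\tau^{-\infty})$ for a quantity bounded by $C_N\tau^{-N}$ for every $N$.

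\begin{defi}
A function $\phi$ on $(X\setminus D)\times I$ is called admissible if $\phi-\tau y$ extends to a $C^2$ function on $X\times I$ and
\begin{align*}
\omega_\phi:=\tau\theta+\ddb(\phi-\tau y)>0\quad\text{on }X.
\end{align*}
It is called smooth if this extension is smooth. We set
\begin{align*}
\E(\phi)=\partial_t\phi-\log\frac{\omega_\phi^n}{\mu}=\partial_t(\phi-\tau y)-\log\frac{\omega_\phi^n}{e^{-y}\mu}.
\end{align*}
\end{defi}

Away from $D$ we have $\ddb y=\theta$, so $\omega_\phi=\ddb\phi$. The form $e^{-y}\mu$ is a smooth positive volume form on $X$ with Ricci form $\theta$. Thus $\E(\phi)$ is continuous on $X\times I$, and a smooth solution of $\E(\phi)=0$ gives a solution of \eqref{krf} in $2\pi\tau c_1(X)$. If $\phi$ and $\psi$ are admissible, then $\omega_\phi\le\omega_\psi$ at a maximum of $\phi-\psi$. Hence, for almost every $t$,
\begin{align}\label{comparison}
\frac d{dt}\max_X(\phi-\psi)\le\max_X\big(\E(\phi)-\E(\psi)\big).
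\end{align}

Let $\gamma=\ii\partial y\wedge\bar\partial y$. Since $e^{-y}\gamma$ is smooth on $X$, there are $b,b_1\in C^\infty(X)$ with $\gamma\wedge\theta^{n-1}=b\mu$ and $\theta^n=b_1e^{-y}\mu$. If $\Phi$ is a function of $y$ with derivative $p$, then
\begin{align}\label{radial}
\ddb\Phi=p\theta+p_y\gamma,\qquad(\ddb\Phi)^n=\big(b\,(p^n)_y+b_1p^ne^{-y}\big)\mu.
\end{align}
Taking $\Phi=F$, so that $p^n=y$, we see from \eqref{decay} that $b=1$ on $D$. Therefore $b=1+O(e^{-y/2})$.

We now define the barriers. For $\kappa\in[1,2]$ and $y\ge1$, let
\begin{align*}
L_\kappa(\eta)&=\kappa^{-1}\log(1+e^{\kappa\eta}),\\
p_\kappa^n&=y-L_\kappa(\eta)=\tau^n-L_\kappa(-\eta),\\
F_\kappa(y,t)&=\frac n{n+1}+\int_1^yp_\kappa(y',t)\,dy'.
\end{align*}
Here $p_\kappa^n\ge\frac12$ and $0\le\min\{y,\tau^n\}-p_\kappa^n\le\log2$. Differentiation gives
\begin{align}\label{derivatives}
(p_\kappa^n)_y=\frac1{1+e^{\kappa\eta}}=e^{-\kappa L_\kappa(\eta)},\qquad
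\partial_tp_\kappa=-\Big(\frac\tau{p_\kappa}\Big)^{n-1}L_\kappa'(\eta).
\end{align}
Fix a smooth function $\chi:\mathbb R\to[0,1]$ which equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac12,\infty)$, and put
\begin{align*}
\phi_\kappa=\phi_\TY+\chi(y/\tau^n)(F_\kappa-\phi_\TY).
\end{align*}

\begin{lem}\label{lem-barrier}
Each $\phi_\kappa$ is admissible, and $\phi_1$ is smooth. There is a constant $C_0$ such that
\begin{enumerate}
\item[(i)] $-C\tau^{-1}\le\E(\phi_1)\le O(\tau^{-\infty})$;
\item[(ii)] $\E(\phi_\kappa)\ge-O(\tau^{-\infty})$ whenever $(\kappa-1)\tau\ge C_0$;
\item[(iii)] $|\phi_\kappa-\phi_1|\le C(\kappa-1)\tau^{1-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first consider the region $y\le\tau^n/2$. For $1\le y\le\tau^n/2$, the function $L_\kappa$ and all its derivatives are $O(e^{-\tau^n/2})$ at $\eta$. So $F_\kappa-F$ and all its derivatives in $(y,t)$ are $O(\tau^{-\infty})$. Take local coordinates $(z',z_n)$ with $D=\{z_n=0\}$. In the coordinates $(z',\log z_n)$, the derivatives of $y$ are bounded. By \eqref{radial}, the coefficients of $\omega_\Cal$ and of its inverse, and their derivatives, are bounded by powers of $y$. Together with \eqref{decay}, this shows that on $\{y\le\tau^n/2\}$
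\begin{align}\label{glue}
\phi_\kappa-\phi_\TY=O(\tau^{-\infty})
\end{align}
with all space and time derivatives, measured by $\omega_\TY$. Hence $\omega_{\phi_\kappa}>0$ and $\E(\phi_\kappa)=O(\tau^{-\infty})$ there.

Next let $y\ge\tau^n/2$, so that $\phi_\kappa=F_\kappa$. Put $\rho=e^{-\kappa y}=|S|^{2\kappa}$. Then $\tau-p_\kappa$ is a smooth function of $(\rho,t)$ which vanishes at $\rho=0$. Since $dy=-d\rho/(\kappa\rho)$, the function $F_\kappa-\tau y$ is also smooth in $(\rho,t)$. So it is $C^2$ across $D$, and smooth if $\kappa=1$. By \eqref{radial}, $\omega_{\phi_\kappa}\ge p_\kappa\theta>0$. This proves admissibility.

Write $\partial_tF_\kappa=-L_\kappa(\eta)-E$. By \eqref{derivatives},
\begin{align*}
E=\int_{1-\tau^n}^{\eta}\Big(\Big(\frac\tau{p_\kappa}\Big)^{n-1}-1\Big)L_\kappa'(\sigma)\,d\sigma-L_\kappa(1-\tau^n),
\end{align*}
where $p_\kappa^n=\tau^n-L_\kappa(-\sigma)$ in the integral. The integrand is nonnegative. The part $\sigma\le-\tau$ contributes at most $C\tau^{n-1}L_\kappa(-\tau)=O(\tau^{-\infty})$. For $\sigma\ge-\tau$, we have
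\begin{align*}
\Big(\frac\tau{p_\kappa}\Big)^{n-1}-1\le C\tau^{-n}L_\kappa(-\sigma)\le C\tau^{1-n}.
\end{align*}
Since $\int_{\mathbb R}L_\kappa(-\sigma)L_\kappa'(\sigma)d\sigma\le C$ and $n\ge2$, it follows that
\begin{align}\label{E}
-O(\tau^{-\infty})\le E\le C_0\tau^{-1}\min\{L_\kappa(\eta),1\}+O(\tau^{-\infty}).
\end{align}
By \eqref{radial} and \eqref{derivatives},
\begin{align*}
e^{-\E(\phi_\kappa)}&=e^E\big(b\,e^{-(\kappa-1)L_\kappa(\eta)}+b_1p_\kappa^ne^{-p_\kappa^n}\big)\\
&=e^{E-(\kappa-1)L_\kappa(\eta)}+O(\tau^{-\infty}).
\end{align*}
Now (i) and (ii) follow from \eqref{E}.

Finally, $L_\kappa(\eta)=\max\{\eta,0\}+\kappa^{-1}\log(1+e^{-\kappa|\eta|})$, so
\begin{align*}
|p_\kappa^n-p_1^n|\le C(\kappa-1)e^{-|\eta|/2}.
\end{align*}
Both $p_\kappa$ and $p_1$ are at least $\tau/2$ for $y\ge\tau^n/2$, and at least $1/2$ for $y\ge1$. Integrating $|p_\kappa-p_1|$ over these two ranges gives (iii).
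\end{proof}

We write $\hat\omega=\omega_{\phi_1}$. The next lemma describes this metric at the scale of the cigars. On $\mathbb C^{n-1}\times\mathbb C$ with coordinates $(\xi,w)$, let
\begin{align*}
\omega_\Sigma(s)=\omega_{\mathbb C^{n-1}}+\frac{\ii\,dw\wedge d\bar w}{e^s+|w|^2},\qquad s\in\mathbb R.
\end{align*}
This is the product of $\mathbb C^{n-1}$ and the cigar. Its scalar curvature at $s=0$ is $(1+|w|^2)^{-1}$.

\begin{lem}\label{lem-model}
Let $t_j\to-\infty$ and $x_j\in X$. Denote by $\tau_j,\lambda_j,y_j,\eta_j$ the values of $\tau,\lambda,y,\eta$ at $(x_j,t_j)$, with $\eta_j=+\infty$ if $x_j\in D$. After passing to a subsequence, there are local biholomorphisms $f_j$ from open sets exhausting $\mathbb C^n$ to $X$, and a convergent sequence $a_j$ with $f_j(a_j)=x_j$, such that
\begin{align*}
\lambda_jf_j^*\hat\omega(t_j+s/\lambda_j)
\end{align*}
converges in $C^\infty_{\rm loc}(\mathbb C^n\times\mathbb R)$, and one of the following holds.
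\begin{enumerate}
\item[(a)] $\eta_j$ is bounded below, the $f_j$ are injective, $a_j=(0,w_j)$ with $|w_j|^2=(1+o(1))e^{-\eta_j}$, and the limit is $\omega_\Sigma(s)$.
\item[(b)] $\eta_j\to-\infty$, and the limit is the static Euclidean metric.
\end{enumerate}
In particular,
\begin{align}\label{curv}
|{\rm Rm}(\hat\omega)|_{\hat\omega}+|\partial_t\hat\omega|_{\hat\omega}\le C\lambda.
\end{align}
\end{lem}

\begin{proof}
If $y_j$ is bounded, then $\hat\omega=\omega_\TY$ on a fixed neighborhood of the points $x_j$, and (b) holds in dilated coordinates. So assume that $y_j\to+\infty$. We choose coordinates $(z',z_n)$ centered on $D$, with bounds independent of $j$, such that $z'(x_j)=0$ and
\begin{align*}
y=-\log|z_n|^2+q(z),\qquad\theta=\ddb q.
\end{align*}
Multiplying $z_n$ by the exponential of an affine function, and changing $z'$ linearly, we may assume that $q(0)=0$, $dq(0)=0$, and that $\theta|_D$ is Euclidean at $0$. We have
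\begin{align}\label{model}
\ddb F_1=p_1\theta+\frac{\gamma}{np_1^{n-1}(1+e^\eta)}.
\end{align}
All limits below are in $C^\infty_{\rm loc}$ in the variables $(\xi,w,s)$. Note that $\tau_j^n-\tau^n\to s$ when $t=t_j+s/\lambda_j$.

Suppose that $\eta_j$ is bounded below. Define $f_j$ by
\begin{align*}
z'=(\lambda_j\tau_j)^{-1/2}\xi,\qquad z_n=e^{-\tau_j^n/2}w.
\end{align*}
On compact sets, $\hat\omega$ is given by \eqref{model} for large $j$, and
\begin{align*}
|w|^2e^\eta\to e^s,\quad p_1/\tau_j\to1,\quad w\,\partial y\to-dw,\quad\lambda_j\tau_j\theta\to\omega_{\mathbb C^{n-1}}.
\end{align*}
Multiplying the numerator and denominator in \eqref{model} by $|w|^2$, we obtain (a).

Suppose that $\eta_j\to-\infty$. Put $r_j=(\lambda_jy_j^{1/n})^{-1/2}$ and $\epsilon_j=(ny_j)^{1/2}r_j$. Then $\epsilon_j\le1$, because $y_j\le\tau_j^n$. Define $f_j$ by
\begin{align*}
z'=r_j\xi,\qquad z_n=z_n(x_j)e^{\epsilon_jw}.
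\end{align*}
Since $|z_n(x_j)|\le Ce^{-y_j/2}$, we have $r_j^{-1}dz_n\to0$. Hence
\begin{align*}
r_j^{-2}\theta\to\omega_{\mathbb C^{n-1}},\quad\epsilon_j^{-1}\partial y\to-dw,\quad e^\eta\to0,\quad p_1y_j^{-1/n}\to1.
\end{align*}
So $\lambda_jf_j^*\ddb F_1$ converges to the Euclidean metric, and the same computation applies to $\lambda_jf_j^*\omega_\Cal$. By \eqref{decay} and the first paragraph of the proof of Lemma \ref{lem-barrier}, the function $\phi_1-F_1=(1-\chi)(\phi_\TY-F_1)$ tends to zero on these charts with all space and time derivatives, measured by $\omega_\Cal$. Parabolic rescaling by $\lambda_j\ge1$ does not increase the $C^k$ norms of its complex Hessian. This proves (b).

Since the sequence was arbitrary, \eqref{curv} follows.
\end{proof}

We recall three standard facts on \eqref{krf}. First, a solution on $X$ exists as long as its cohomology class is K\"ahler \cite{TZ}. Second, for a fixed K\"ahler metric $\omega'$, both $\Box\log\tr_{\omega'}\omega$ and $\Box\log\tr_\omega\omega'$ are at most $C(n)|{\rm Rm}(\omega')|\,\tr_\omega\omega'$ (cf. \cite{SoW}). Third, if a solution on $B\times[-1,0]$, where $B\subset\mathbb C^n$ is a ball, is uniformly equivalent to the Euclidean metric, then all its derivatives are bounded on compact subsets of $B\times(-1,0]$ in terms of the equivalence constant \cite{ShW}. We refer to the last fact as the interior estimates.

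\begin{prop}\label{prop-exist}
There is a smooth admissible solution $\phi$ of $\E(\phi)=0$ for $t\in(-\infty,0)$ such that, for $\tau\ge\tau_0$,
\begin{align}\label{close}
|\phi-\phi_1|\le C\tau^{-n},\qquad C^{-1}\hat\omega\le\omega_\phi\le C\hat\omega.
\end{align}
\end{prop}

\begin{proof}
For $T>\tau_0$, let $\phi^T$ solve $\E(\phi^T)=0$ on $[-T,0)$ with $\phi^T=\phi_1$ at $t=-T$. We prove \eqref{close} for $\phi^T$ on $[-T,-\tau_0]$. Write $u=\phi^T-\phi_1$ and $\omega=\omega_{\phi^T}$.

By \eqref{comparison} and Lemma \ref{lem-barrier} (i), $u\ge-O(\tau^{-\infty})$. For the upper bound, fix $\tau\in[\tau_0,T]$ and let $\kappa=1+C_0/\tau$. Then Lemma \ref{lem-barrier} (ii) holds on the whole interval $[-T,-\tau]$. By \eqref{comparison} and Lemma \ref{lem-barrier} (iii), at time $-\tau$ we have
\begin{align*}
\phi^T-\phi_\kappa\le C(\kappa-1)T^{1-n}+O(\tau^{-\infty}).
\end{align*}
Using (iii) once more, we get $|u|\le C\tau^{-n}$.

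Let $\Theta$ be either $\tr_{\hat\omega}\omega$ or $\tr_\omega\hat\omega$, and let $e_1,\dots,e_n$ be the eigenvalues of $\omega$ with respect to $\hat\omega$. The time dependence of $\hat\omega$ adds at most $C|\partial_t\hat\omega|_{\hat\omega}$ to $\Box\log\Theta$. So \eqref{curv} gives
\begin{align*}
\Box\log\Theta\le C_1\lambda\Big(1+\sum_ie_i^{-1}\Big).
\end{align*}
On the other hand,
\begin{align*}
\Box u=\sum_i(\log e_i+e_i^{-1})-n-\E(\phi_1).
\end{align*}
Consider a maximum point of $\log\Theta-2C_1\lambda u$ on $X\times[-T,-\tau_0]$. If it lies at $t=-T$, then $\Theta=n$ there. Otherwise $\Box$ of this function is nonnegative there. Since $\E(\phi_1)$ and $u\lambda^{-1}\partial_t\lambda$ are bounded, we obtain
\begin{align*}
\sum_i\Big(\log e_i+\frac1{2e_i}\Big)\le C
\end{align*}
at this point. The function $\log e+1/(2e)$ is proper and bounded below on $(0,\infty)$, so $\Theta\le C$ at this point. As $\lambda u$ is bounded, $\Theta\le C$ everywhere. This proves \eqref{close} for $\phi^T$.

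By the interior estimates and elliptic regularity, a subsequence of $\phi^T-\tau y$ converges smoothly on compact subsets of $X\times(-\infty,-\tau_0]$ as $T\to\infty$. The limit satisfies \eqref{close}, and it extends to all $t<0$ by \cite{TZ}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Let $\omega=\omega_\phi$, where $\phi$ is given by Proposition \ref{prop-exist}. Take any sequence $(x_j,t_j)$ and the maps $f_j$ of Lemma \ref{lem-model}. By \eqref{close} and the interior estimates, the flows $\lambda_jf_j^*\omega(t_j+s/\lambda_j)$ are bounded in $C^\infty_{\rm loc}$. They differ from the corresponding rescalings of $\hat\omega$ by $\ddb$ of the functions $\lambda_jf_j^*(\phi-\phi_1)=O(\tau_j^{-1})$. Hence they converge smoothly to the limit in Lemma \ref{lem-model}. This proves (4). Since the sequence was arbitrary, it also shows that, uniformly on $X$,
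\begin{align*}
R=n\tau^{n-1}\Big(\frac1{1+e^{\tau^n}|S|^2}+o(1)\Big).
\end{align*}
This gives (1).

On a compact subset of $X\setminus D$, we have $\phi_1=\phi_\TY$ for large $\tau$. So (3) follows in the same way from \eqref{close} and the interior estimates, without rescaling.

It suffices to prove (2) for $\hat\omega$. Fix a large constant $y_*$. By \eqref{decay} and \eqref{glue}, $\hat\omega$ is uniformly equivalent to \eqref{model} on $\{y\ge y_*\}$. The coefficient $(p_1)_y$ of $\gamma$ is comparable to $y^{\frac1n-1}$ for $y_*\le y\le\tau^n$, and to $\tau^{1-n}e^{-\eta}$ for $y\ge\tau^n$. Thus
\begin{align*}
\ell=\int_{y_*}^\infty\sqrt{(p_1)_y}\,dy
\end{align*}
is comparable to $\tau^{\frac{n+1}2}$. Every curve from $\{y=y_*\}$ to $D$ has length at least $C^{-1}\ell$. Conversely, in a fixed finite atlas along $D$, every point of $\{y\ge y_*\}$ is joined to $\{y=y_*\}$ by a radial segment in the variable $z_n$, of length at most $C(\ell+\sqrt\tau)$. The set $\{y\le y_*\}$ has bounded diameter in $(X,\hat\omega)$. This proves (2).
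\end{proof}

\section{Proof of Theorem \ref{upper}}

Let $\omega(t)$ be as in Theorem \ref{upper}. Since $\Box R=|\Ric|^2\ge R^2/n$ and the flow is ancient, $R\ge0$. At $t=-1$, choose a function $v\ge1$ with $\ddb v=\omega-\Ric(\omega)$, and extend it by $\partial_tv=-\tau R$. Since $\partial_t\Ric(\omega)=\ddb R$, we have for $t\le-1$
\begin{align}\label{v}
v\ge1,\qquad\ddb v=\omega-\tau\Ric(\omega),\qquad\Delta v\le n,\qquad\Box v=-n.
\end{align}
Put $G=g^{i\bar j}v_iv_{\bar j}$. The Bochner formula and \eqref{v} give
\begin{align}\label{bochner}
\Box G=-|v_{ij}|^2-|v_{i\bar j}|^2,\qquad\Box(\tau^2R)=|v_{i\bar j}|^2-n.
\end{align}

The quotient $G/v$ was estimated by Perelman in terms of an initial metric (cf. \cite{ST}). An ancient solution has no initial metric. Instead, we combine a differential inequality like the one used in \cite{Br,DZ} with a refined Hessian inequality of the kind used by Cheng-Yau \cite{CY}.

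\begin{lem}\label{lem-grad}
$G\le2nv$ on $X\times(-\infty,-1]$.
\end{lem}

\begin{proof}
For $1<\alpha\le2$ and $K\ge0$, let $H=G/(v+K)^\alpha$ and $M(t)=\max_XH(\cdot,t)$. Then $M$ is locally Lipschitz, and for almost every $t$ its derivative equals $\partial_tH$ at a maximum point. Suppose that $G>0$ at such a point, and choose a unitary frame with $v_1=\sqrt G$. The condition $\partial H=0$ gives
\begin{align*}
v_{11}+v_{1\bar1}=\beta:=\frac{\alpha G}{v+K}.
\end{align*}
By the Cauchy-Schwarz inequality,
\begin{align*}
|v_{ij}|^2+|v_{i\bar j}|^2\ge\frac{\beta^2}2+2\Big(\frac\beta2-v_{1\bar1}\Big)^2+\sum_{j\ge2}v_{j\bar j}^2\ge\frac{\beta^2}2+\frac1n\Big(\frac\beta2-\Delta v\Big)^2.
\end{align*}
By \eqref{v} and \eqref{bochner}, at the same point
\begin{align*}
G\,\Box\log H=-|v_{ij}|^2-|v_{i\bar j}|^2+\Big(1-\frac1\alpha\Big)\beta^2+n\beta.
\end{align*}
Since $\Delta\log H\le0$ and $\Delta v\le n$, it follows that
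\begin{align}\label{ode}
G\,\partial_t\log H\le-\Big(\frac1\alpha-\frac12\Big)\beta^2-\frac1n\Big(\frac\beta2-n\Big)_+^2+n\beta.
\end{align}

\begin{claim}\label{claim}
$G\le64n^2v$.
\end{claim}

Take $\alpha=2$ and $K>0$. If $M(t)\ge16n^2/K$, then $\beta=2H(v+K)\ge32n^2$, and the right side of \eqref{ode} is at most $-\beta^2/(32n)$. As $\beta^2=4GH$, we get
\begin{align*}
\frac d{dt}\frac1{M(t)}\ge\frac1{8n}.
\end{align*}
So if $M(t_0)>16n^2/K$ for some $t_0$, the same holds at all earlier times, and $1/M$ reaches zero in finite backward time. This is impossible. Hence $G\le16n^2(v+K)^2/K$ for every $K>0$. At a given point we choose $K=v$, which proves the claim.

Now take $K=0$ and $1<\alpha<2$. At a maximum point, \eqref{ode} gives
\begin{align*}
\partial_t\log H\le\frac\alpha v\Big(n-\frac{2-\alpha}2\cdot\frac Gv\Big).
\end{align*}
Here $G/v\ge H$, and $v^{\alpha-1}\le64n^2/H$ by Claim \ref{claim}. So for every $m>2n/(2-\alpha)$ there is $c>0$ such that $(\log M)'\le-c$ whenever $M\ge m$. Since the flow is ancient and $M\le64n^2$, we conclude that $M\le2n/(2-\alpha)$. Letting $\alpha\to1$ proves the lemma.
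\end{proof}

The next inequality takes the place of the Harnack inequality. Its proof uses averages against the conjugate heat kernel, as in \cite{Ba,JS,LZ}.

\begin{prop}\label{prop-scalar}
On $X\times(-\infty,-1]$ we have
\begin{align*}
G+\tau^2R\le2nv+c_n\tau,\qquad c_n=2n^2+3n.
\end{align*}
\end{prop}

\begin{proof}
Let $Z=G+\tau^2R-v$. By \eqref{v} and \eqref{bochner}, $\Box Z=-|v_{ij}|^2\le0$. Fix $(x,t)$ and let $\nu_s$, $s<t$, be the conjugate heat kernel measures based at this point. They are probability measures which tend to $\delta_x$ as $s\to t$, and $\frac d{ds}\int h\,d\nu_s=\int\Box h\,d\nu_s$ for every smooth function $h$.

The function $r(s)=\int R\,d\nu_s$ satisfies $r'\ge r^2/n$ on $[2t,t)$, so $r(2t)\le n/\tau$. Also $\int v\,d\nu_{2t}=v(x,t)+n\tau$. By Lemma \ref{lem-grad},
\begin{align*}
Z(x,t)\le\int Z\,d\nu_{2t}\le(2n-1)\big(v(x,t)+n\tau\big)+4n\tau.
\end{align*}
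This is the required inequality.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{upper}]
Since $\tau\partial_\tau v=\tau^2R$, Proposition \ref{prop-scalar} gives
\begin{align*}
\tau\partial_\tau(v+c_n\tau)\le2n(v+c_n\tau).
\end{align*}
Integrating from $\tau=1$, we get $v\le C\tau^{2n}$. By Proposition \ref{prop-scalar} again, $R\le C\tau^{2n-2}$.

Averaging $v$ against a conjugate heat kernel based at time $-1$ shows that $\min_Xv\le C\tau$. By Lemma \ref{lem-grad}, $\sqrt v$ is uniformly Lipschitz with respect to $\omega(t)$. Hence $v\le C(\tau+\diam(X,\omega(t))^2)$, and the second bound also follows from Proposition \ref{prop-scalar}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKN} Bakas, I., Kong, S. and Ni, L., \emph{Ancient solutions of Ricci flow on spheres and generalized Hopf fibrations}, J. Reine Angew. Math. \textbf{663} (2012).

\bibitem{Ba} Bamler, R., \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

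\bibitem{BG} Biquard, O. and Guenancia, H., \emph{Degenerating K\"ahler-Einstein cones, locally symmetric cusps, and the Tian-Yau metric}, Invent. Math. \textbf{230} (2022).

\bibitem{BBLL} Bourni, T., Buttsworth, T., Lafuente, R. and Langford, M., \emph{Ancient Ricci flows of bounded girth}, preprint (2023).

\bibitem{Br} Brendle, S., \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020).

\bibitem{BK} Brendle, S. and Kapouleas, N., \emph{Gluing Eguchi-Hanson metrics and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{Ca} Cao, H.-D., \emph{On Harnack's inequalities for the K\"ahler-Ricci flow}, Invent. Math. \textbf{109} (1992).

\bibitem{CY} Cheng, S.-Y. and Yau, S.-T., \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975).

\bibitem{DHS} Daskalopoulos, P., Hamilton, R. and Sesum, N., \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. \textbf{91} (2012).

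\bibitem{DZ} Deng, Y. and Zhu, X., \emph{A note on compact $\kappa$-solutions of K\"ahler-Ricci flow}, arXiv preprint (2018).

\bibitem{Ha} Hamilton, R., \emph{The Harnack estimate for the Ricci flow}, J. Differential Geom. \textbf{37} (1993).

\bibitem{He} Hein, H.-J., \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{HSVZ} Hein, H.-J., Sun, S., Viaclovsky, J. and Zhang, R., \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{JS} Jian, W. and Song, J., \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem{Li} Li, Y., \emph{Ancient solutions to the K\"ahler Ricci flow}, Geom. Topol. \textbf{28} (2024).

\bibitem{LZ} Li, Y. and Zhang, J., \emph{Scalar curvature bounds and tangent cones for K\"ahler-Ricci shrinkers}, arXiv:2610.05643.

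\bibitem{ST} Sesum, N. and Tian, G., \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu \textbf{7} (2008).

\bibitem{ShW} Sherman, M. and Weinkove, B., \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. \textbf{257} (2012).

\bibitem{SoW} Song, J. and Weinkove, B., \emph{An introduction to the K\"ahler-Ricci flow}, in Lecture Notes in Math. \textbf{2086}, Springer, 2013.

\bibitem{TY} Tian, G. and Yau, S.-T., \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem{TZ} Tian, G. and Zhang, Z., \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B \textbf{27} (2006).

\end{thebibliography}

\end{document}
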